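\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{cor}{Corollary}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\dbar}{\overline\partial}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Mer}{\operatorname{Mer}}

\title[Holomorphic functions on K\"ahler surfaces]{Holomorphic functions on complete K\"ahler surfaces with positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every complete noncompact K\"ahler surface with positive Ricci curvature carries a nonconstant holomorphic function. It is enough that the Ricci curvature be nonnegative everywhere and positive at one point. Nothing is assumed about the volume growth, the size of the curvature, or the topology. The proof studies the field generated by quotients of pluri-anticanonical sections. When this field is large, the function comes from an $L^2$ estimate or from the leaf space of a foliation. Otherwise it comes from a closed positive current which lives on the boundary of the surface in a projective model.
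\end{abstract}
\maketitle

\section{Introduction}

A basic problem in the function theory of complete noncompact K\"ahler manifolds is to decide which positivity conditions on the curvature produce holomorphic functions. Greene and Wu \cite{GW} proved that positive sectional curvature makes the manifold Stein. For bisectional curvature we refer to Ni-Tam \cite{NT} and Liu \cite{L1}. Recently Datar-Pingali-Seshadri \cite{DPS} uniformized surfaces of positive sectional curvature, and a proof of Yau's uniformization conjecture for positive bisectional curvature appeared in the preprint \cite{OAI}. Under all these hypotheses Busemann functions are plurisubharmonic (psh). If only the Ricci curvature is positive, they are merely subharmonic, and already the first question is unclear:

\begin{question}\label{q}
Does a complete noncompact K\"ahler manifold with positive Ricci curvature admit a nonconstant holomorphic function?
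\end{question}

Earlier work on positive Ricci curvature is mostly directed at Yau's compactification problem \cite[Problem 71]{Y2}. Mok \cite{Mok} obtained quasiprojectivity from Euclidean volume growth, quadratic decay of the scalar curvature and $\int Ric^n<\infty$. Dai and Liu \cite[Theorem 1.5]{DL} have shown that Euclidean volume growth alone suffices. Without it, Liu and Zhu \cite{LZ} found examples in every dimension $n\geq 3$ which have no compactification. For arbitrary volume growth, Wang \cite{W} bounded the dimension of spaces of polynomial growth holomorphic functions from above. To our knowledge, no existence theorem was known in any dimension $n\geq 2$ under a Ricci condition alone.

We answer Question \ref{q} in complex dimension two:

\begin{theorem}\label{main}
Let $(M,\omega)$ be a connected complete noncompact K\"ahler surface. Assume that $Ric\geq 0$, and that $Ric>0$ at one point. Then $M$ admits a nonconstant holomorphic function.
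\end{theorem}

The statement is sharp in three respects. Positivity at one point cannot be dropped, since the flat quotient of $\C^2$ by a generic lattice of rank three has only constant holomorphic functions. One cannot ask for polynomial growth, as the product of two cigar metrics shows. Finally, one cannot ask for two independent functions, as the product of a cigar and $\PP^1$ shows. We make no claim about Question \ref{q} in higher dimensions.

Theorem \ref{main} can be read as a compactness theorem, or as an obstruction to complete metrics:

\begin{cor}\label{corcurve}
Let $M$ be a connected complete K\"ahler surface with $Ric\geq 0$ and $Ric>0$ at one point. If $M$ contains an irreducible compact curve of positive self-intersection, then $M$ is compact.
\end{cor}

\begin{cor}\label{corball}
Let $X$ be a connected compact complex surface, and let $B$ be a nonempty compact subset of a coordinate ball, with $X\backslash B$ connected. Then $X\backslash B$ has no complete K\"ahler metric with $Ric\geq 0$ and $Ric>0$ at one point.
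\end{cor}

Let us explain the proof. The $L^2$ method gives many sections of $K^{-k}$. Let $\F$ be the field of their quotients. It contains two independent functions $z_1, z_2$, and we distinguish two cases according to the degree of $\F$ over $\C(z_1,z_2)$. If the degree is infinite, there are sections vanishing to very high order. Either they cut out a point, or they define a foliation with a noncompact leaf space. Both possibilities give a holomorphic function. Here we use the differentiation argument of Ein-K\"uchle-Lazarsfeld \cite{EKL}; compare Hwang-Keum \cite{HK} for foliations obtained in this way on projective manifolds.

If the degree is finite, a dense open part of $M$ embeds in a projective surface, although we cannot say that the complement is algebraic. We integrate the Ricci form against cut-off functions by means of pluri-anticanonical sections and the Poincar\'e-Lelong formula, a technique used in \cite{Mok} and \cite[Section 3]{L2}. Our cut-off functions come from a Green function, so the resulting inequalities are versions of the main theorems of Carlson-Griffiths \cite{CG}; see Dong \cite{Do} for this theory under $Ric\geq 0$. In the limit we get a closed positive current which vanishes on $M$. As in McQuillan's work on entire curves \cite{Mc}, its class is nef, and we consider it on all blow-ups at once, in the manner of \cite{BFJ}. The decisive fact is that its anticanonical degree has a positive lower bound \emph{independent of the blow-up}. This forces the class to be either uniformly big or a multiple of the fiber of a ruling. The first alternative gives a psh function on $M$ which is strictly psh somewhere. The second gives a fiber which misses $M$.

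\medskip

Notation: We put $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\dbar$, $\rho=\frac{1}{2\pi}Ric$, $K=K_M$ and $M^+=\{\rho>0\}$. Norms of sections of $K^{-k}$ are induced by $\omega$, so that $dd^c\log|s|^2=[s=0]-k\rho$. The field of meromorphic functions is $\Mer(M)$. The constant $C$ may change from line to line. Recall that $M$ has infinite volume \cite{Y1}.

\section{The case of infinite degree}

Proof of Theorem \ref{main}:

We shall use Demailly's $L^2$ estimate \cite[Th\'eor\`eme 5.1]{De} in the following form. Let $Y$ be a complex surface which admits a complete K\"ahler metric. Let $L$ be a line bundle with a possibly singular metric whose curvature dominates a continuous $(1,1)$-form $\gamma\geq 0$. If $\alpha$ is a $\dbar$-closed $L$-valued $(2,1)$-form with $\int|\alpha|^2_\gamma<\infty$, then $\alpha=\dbar u$ with $\int|u|^2\leq C\int|\alpha|_\gamma^2$. Here the $(2,0)$ factor supplies the volume form, and $\gamma$ measures the $(0,1)$ factor. Taking $Y=M$ and $L=K^{-k-1}$, we obtain

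\begin{lemma}\label{l2}
Let $k\geq 0$, and let $\psi$ be a quasi-psh function with $(k+1)\rho+dd^c\psi\geq 0$. Let $\sigma$ be a smooth compactly supported section of $K^{-k}$. Assume that near the support of $\dbar\sigma$, this current is strictly positive and $e^{-\psi}$ is integrable. Then there is $s\in H^0(M,K^{-k})$ with $\int_M|s-\sigma|^2e^{-\psi}dV<\infty$.
\end{lemma}

If $\psi\leq 3\log|y|^2+C$ in local coordinates $y$ and $\sigma$ is holomorphic near $y=0$, then $s$ and $\sigma$ have the same $1$-jet at $y=0$. Apply this at a point of $M^+$ with $\psi=3\chi\log|y|^2$, where $\chi$ is a cut-off function. For a large integer $m$, fixed from now on, we obtain $s_0,s_1,s_2\in H^0(M,K^{-m})$ such that
\begin{equation}\label{sl2}
\int_M\sum|s_i|^2dV<\infty,
\end{equation}
and such that $z_1=s_1/s_0$, $z_2=s_2/s_0$ satisfy $dz_1\wedge dz_2\not\equiv 0$. Set
$$M^\circ=\{s_0\neq 0,\ dz_1\wedge dz_2\neq 0\},\qquad \gamma=dd^c\log(1+|z|^2).$$
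Let $\F\subset\Mer(M)$ be the field of all quotients $a/b$ with $a,b\in H^0(M,K^{-k})$, $k\geq 0$. No growth condition is imposed on $a,b$. There are two cases:
\begin{itemize}
\item $[\F:\C(z_1,z_2)]=\infty$;
\item $[\F:\C(z_1,z_2)]<\infty$.
\end{itemize}
In this section we treat the first one, which includes transcendental extensions. We argue by contradiction, so \emph{throughout this section we assume $\mathcal{O}(M)=\C$}.

\begin{claim}\label{clisolated}
Let $x\in M^+$. Consider finitely many $v_i\in H^0(M,K^{-k_i})$ with $k_i\geq 1$ and $\ord_xv_i\geq 4k_i$. Then $x$ is not an isolated common zero of the $v_i$.
\end{claim}
\begin{proof}
After taking powers, we may assume all $k_i=k$. The function $\psi=\frac{3}{4k}\log\sum|v_i|^2$ satisfies $\rho+dd^c\psi\geq\rho/4$, and $\psi\leq 3\log|y|^2+C$ in coordinates centered at $x$. If $x$ were isolated, $\psi$ would be smooth on a punctured neighborhood of $x$. Lemma \ref{l2}, applied to the function $\sigma=\chi y_1$, would give a holomorphic function with differential $dy_1$ at $x$.
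\end{proof}

Choose a countably generated graded subalgebra $A=\bigoplus A_k$ of $\bigoplus H^0(M,K^{-k})$, containing $s_0,s_1,s_2$, whose field $\F_A$ of degree zero quotients still has infinite degree over $\C(z_1,z_2)$. Fix a countable basis of each $A_k$, and let $V_{k,n}$ be the span of its first $n$ elements. Using the frame $\partial_{z_1}\wedge\partial_{z_2}$ of $K^{-1}$, we regard sections as elements of $\Mer(M)$ which are holomorphic on $M^\circ$.

For each $k,n,j$, consider the matrix $(\partial_z^\alpha v)$, where $|\alpha|<j$ and $v$ runs through the basis of $V_{k,n}$. Call $x_0\in M^+\cap M^\circ$ \emph{very general} if all these matrices have their maximal rank at $x_0$. This excludes countably many proper analytic subsets. Near such a point, the spaces $\{v\in V_{k,n}:\ord_xv\geq j\}$ form a holomorphic vector bundle. The set of vanishing orders of elements of $A_k$ is the same at all very general points.

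\begin{claim}\label{clsiegel}
For some $k_0\geq 1$, a nonzero element of $A_{k_0}$ has order $j_0>12k_0$ at a very general point.
\end{claim}
\begin{proof}
Otherwise $\dim A_k\leq Ck^2$ for $k\geq 1$, and we use Siegel's counting argument. Let $w=a/b$ with $a,b\in A_{m'}$, and suppose that $1,w,\dots,w^{l-1}$ are independent over $\C(z_1,z_2)$. The sections $s_0^kb^lz^\alpha w^i$, where $|\alpha|\leq k$ and $i<l$, are independent elements of $A_{mk+m'l}$. Letting $k\to\infty$, we get $l\leq 2Cm^2$. By the primitive element theorem, $\F_A$ has finite degree. This is a contradiction.
\end{proof}

Fix $V=V_{k_0,n}$ in which the order $j_0$ occurs. By linear algebra over $\Mer(M)$, there is a finite sum
$$S(x,y)=\sum c_i(x)v_i(y),\qquad c_i\in\Mer(M),\quad v_i\in V,$$
such that $S(x,\cdot)$ has order exactly $j_0$ at $x$, for $x$ outside a proper analytic set. Take a very general $x_0$ outside this set and the poles of the $c_i$, and put $v=S(x_0,\cdot)$.

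A \emph{family of type $(k,j)$} is a finite sum $s(x,y)=\sum b_i(x)w_i(y)$, with $w_i\in A_k$ and $b_i$ holomorphic near $x_0$, which vanishes to order at least $j$ along the diagonal $\Delta$. Every element of $A_k$ with order at least $j$ at $x_0$ equals $s(x_0,\cdot)$ for some such family. An $x$-derivative of a family of type $(k,j)$ has type $(k,j-1)$.

\begin{claim}\label{cldivide}
There is an irreducible germ $h(x,y)$ at $(x_0,x_0)$, vanishing on $\Delta$, such that $h^{j-4k}$ divides every family of type $(k,j)$ with $j\geq 4k>0$.
\end{claim}
\begin{proof}
The families of types $(k,4k)$, $k\geq 1$, generate a nonzero ideal in the local ring at $(x_0,x_0)$. Finitely many of them suffice; let $Z\supset\Delta$ be their common zero set. If $\Delta$ were a component of $Z$, then a general $x$ near $x_0$ would be isolated in the slice $\{y:(x,y)\in Z\}$, contrary to Claim \ref{clisolated}. Hence $\Delta\subset\{h=0\}\subset Z$ for some irreducible germ $h$.

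If $h$ divided both $\partial_{x_1}h$ and $\partial_{x_2}h$, it would be a unit times $h(x_0,y)$. This is impossible, because $h$ vanishes on $\Delta$. Say $h$ does not divide $\partial_{x_1}h$. Write a nonzero family of type $(k,j)$ as $s=h^eu$, where $h$ does not divide $u$. Then
$$\partial_{x_1}^es\equiv e!\,(\partial_{x_1}h)^eu\not\equiv 0\pmod h.$$
So $\partial^e_{x_1}s$ is not of type $(k,4k)$, and $e>j-4k$.
\end{proof}

\begin{claim}\label{clfoliation}
The germ $\Gamma=\{h(x_0,\cdot)=0\}$ is a smooth curve. It is tangent to a nonzero meromorphic vector field $\xi$ on $M$, which depends on $S$ but not on $x_0$.
\end{claim}
\begin{proof}
Note that $j_0-4k_0>j_0/2$. As $h(x_0,\cdot)^{j_0-4k_0}$ divides $v$, the germ $h(x_0,\cdot)$ has order one. So $\ell(x)=d_yh(x,x)\neq 0$ near $x_0$. The leading Taylor term of $S(x,\cdot)$ at $x$ is a binary form of degree $j_0$ with coefficients in $\Mer(M)$, and $\ell$ is a factor of multiplicity greater than $j_0/2$. Such a factor is unique up to scale. Since irreducible polynomials over $\Mer(M)$ have simple roots, it is defined over $\Mer(M)$. Let $\xi$ span its kernel.

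Let $y\in\Gamma$ be close to $x_0$. Then $j_0-4k_0\leq\ord_yv\leq j_0$. Apply Claim \ref{cldivide} to a local frame of the bundle $\{v'\in V:\ord_xv'\geq j_0-4k_0\}$. We find that near $y$, the section $v$ is divisible by $h(y,\cdot)^{j_0-8k_0}$. If the smooth germs $\{h(y,\cdot)=0\}$ and $\Gamma$ were different at $y$, we would get
$$\ord_yv\geq (j_0-4k_0)+(j_0-8k_0)>j_0.$$
Thus they agree, and $T_y\Gamma=\ker\ell(y)$.
\end{proof}

Let $\kk=\{u\in\Mer(M):\xi u=0\}$ be the field of first integrals.

\begin{claim}\label{cllinear}
There is a constant $C_0$ such that the $\kk$-span of $A_k$ has dimension at most $C_0k$ over $\kk$, for all $k\geq 1$.
\end{claim}
\begin{proof}
Meromorphic functions $w_1,\dots,w_d$ are independent over $\kk$ if and only if their Wronskian $\det(\xi^{a-1}w_b)$ is not identically zero. Our bases of the $A_k$ give countably many nonzero Wronskians. Since $\xi$ does not depend on $x_0$, we may assume that $\xi$ is holomorphic at $x_0$ and that none of them vanishes there. Thus it suffices to bound $d$ when $w_1,\dots,w_d\in A_k$ have $\C$-independent restrictions to $\Gamma$.

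The sections $\sigma=v^m$ and $\sigma_0=s_0^{k_0}$ belong to $A_{mk_0}$. Along $\Gamma$, they vanish to orders $e\geq 1$ and $0$ respectively. Consider the $kd$ sections
$$\sigma^i\sigma_0^{k-i}w_b\in A_{k'},\qquad 0\leq i<k,\quad 1\leq b\leq d,\quad k'=(mk_0+1)k.$$
A nontrivial linear combination vanishes along $\Gamma$ to order $ei<ek$, where $i$ is the least index which occurs. By Claim \ref{cldivide}, its order at $x_0$ is less than $ek+4k'$. Counting jets at $x_0$, we get $kd\leq(ek+4k')^2$.
\end{proof}

Let $z$ be one of $z_1,z_2$ with $\xi z\neq 0$. It is transcendental over $\kk$. Let $w=a/b$ with $a,b\in A_{m'}$, and suppose that $1,\dots,w^{l-1}$ are independent over $\kk(z)$. Counting as in Claim \ref{clsiegel}, we get $l(k+1)\leq C_0(mk+m'l)$ for all $k\geq 1$. So $l\leq C_0m$. Primitive elements can be chosen as $\C$-linear combinations of generators, hence
\begin{equation}\label{finiteoverk}
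[\kk\F_A:\kk(z)]\leq C_0m.
\end{equation}

The next claim is a case of Stein's construction of complex bases \cite{St}. We include the argument.

\begin{claim}\label{clbase}
Either $\kk=\C$, or $\kk$ embeds in the function field of a compact Riemann surface.
\end{claim}
\begin{proof}
Let $t\in\kk$ be nonconstant. We form the analytic configuration of $\kk$ over the $t$-sphere, in the sense of Weierstrass. An \emph{element} is a collection $(U_u)_{u\in\kk}$ of meromorphic functions on a common disc $|\tau|<\epsilon$ with two properties. First, $U_t=t_0+\tau^e$ or $U_t=\tau^{-e}$ for some $e\geq 1$. Second, no nontrivial rotation of $\tau$ fixes all the $U_u$. We identify elements which differ by shrinking the disc or by rotating it through an $e$-th root of unity. Expanding in $t$ at the points of the punctured disc gives pairwise distinct elements with $e=1$. These discs are the charts of a possibly disconnected Riemann surface $\Sigma$. It is Hausdorff by the identity theorem, and each $u\in\kk$ defines a meromorphic function on it.

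After a locally finite sequence of point blow-ups $\tilde M\to M$, the map $t:\tilde M\to\PP^1$ is holomorphic and its fibers have normal crossings. On a bidisc around any $p\in\tilde M$, the function $t-t(p)$, or $1/t$, is then a power of $\zeta=y_1^ay_2^b$, where $\gcd(a,b)=1$. The nonzero fibers of $\zeta$ are connected. Every $u\in\kk$ satisfies $du\wedge dt=0$. It has no indeterminacy point, since $t$ would take one and the same value on all the level curves of $u$ through such a point. Hence $u=U_u(\zeta)$, and restriction to $y_1=y_2$ shows that $U_u$ is meromorphic at $0$.

Let $\tau$ be the highest power of $\zeta$ through which all the $U_u$ factor. We obtain an element, and a holomorphic map from the bidisc to its chart. These maps agree where $dt\neq 0$, so they define a nonconstant holomorphic map $\tilde M\to\Sigma$ through which all of $\kk$ factors. Its image is a connected Riemann surface. If it were noncompact, it would carry a nonconstant holomorphic function, and so would $\tilde M$ and $M$.
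\end{proof}

By (\ref{finiteoverk}) and Claim \ref{clbase}, the field $\kk\F_A$ is finitely generated over $\C$, of transcendence degree at most two. So it is finite over $\C(z_1,z_2)$. This contradicts the choice of $A$, and proves Theorem \ref{main} in the case of infinite degree.

\section{The case of finite degree}

Now assume $\F=\C(z_1,z_2,w)$, where $w$ is integral over $\C[z_1,z_2]$. Let $P(z,w)$ be its monic minimal polynomial, and let $D(z)$ be the discriminant. Define
$$X_0=\{P=0,\ D\neq 0\}\subset\C^3,\qquad M_0=M^\circ\cap\{D(z)\neq 0\}.$$
Then $X_0$ is a smooth irreducible affine surface, and $(z,w):M_0\to X_0$ is a local biholomorphism. Let $d\lambda$ be the Lebesgue measure in the coordinates $z$.

\begin{claim}\label{clinjective}
The map $(z,w)$ is injective on $M_0$, and $M_0$ admits a complete K\"ahler metric.
\end{claim}
\begin{proof}
Let $p_1\neq p_2$ be points of $M_0$, with cut-off functions $\chi_1,\chi_2$ supported in small disjoint charts. For large $k$, apply Lemma \ref{l2} to $K^{-km}$ with
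$$\psi=k\log\sum|s_i|^2+2\sum_{a=1}^2\chi_a\log|z-z(p_a)|^2,\qquad\sigma=\chi_1s_0^k.$$
The function $s/s_0^k\in\F$ takes the values $1$ and $0$ at $p_1$ and $p_2$. If $p_1,p_2$ had the same image, every element of $\C(z,w)$ would have the same germ at both points, as a function of $z$. This proves injectivity.

For large $l$, the set $M\backslash M_0$ is the zero set of the pluri-anticanonical section $\sigma=s_0^lD(z)\,dz_1\wedge dz_2$. Put $\tau=\log\frac{|\sigma|^2}{1+|\sigma|^2}-1\leq -1$. As $\rho\geq 0$, we have $dd^c\tau\leq 0$ on $M_0$. Therefore
$$\omega-dd^c\tau-dd^c\log(-\tau)\geq\omega+\tau^{-2}d\tau\wedge d^c\tau,$$
and this metric is complete on $M_0$.
\end{proof}

From now on we regard $M_0$ as an open subset of $X_0$. For an integer $a\geq 0$, let $\mathcal{H}_a$ be the space of holomorphic functions in $L^2_a=L^2(M_0,(1+|z|^2)^{-a}d\lambda)$.

\begin{claim}\label{clrational}
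$\mathcal{H}_a$ is finite dimensional and consists of rational functions on $X_0$.
\end{claim}
\begin{proof}
We may assume $a\geq 3$. If $v\in\mathcal{H}_a$, then $vs_0^a\,dz_1\wedge dz_2$ is locally square integrable on $M$, so it extends to a holomorphic section of $K^{1-ma}$. The same holds for $s_0^a\,dz_1\wedge dz_2$. Thus $v\in\F$.

Let $E_d$ be the set of $v\in\mathcal{H}_a$ satisfying $Q(z)v=Q'(z,w)$ for some polynomials of degree at most $d$ with $Q\neq 0$. These sets are closed, and they cover $\mathcal{H}_a$. By Baire's theorem some $E_d$ has interior, so $\mathcal{H}_a=E_{2d}$. Hence the vanishing orders of the nonzero elements of $\mathcal{H}_a$ at a fixed point are bounded, and the dimension is finite.
\end{proof}

The following is proved by a division argument; compare Diederich-Pflug \cite{DP} for the use of division on complete K\"ahler domains.

\begin{prop}\label{propnull}
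$X_0\backslash M_0$ has measure zero.
\end{prop}
\begin{proof}
Suppose that it contains a compact set $B$ of positive measure. For $x\in X_0$ and $p\in B$, set
$$\zeta=z(x)-z(p),\qquad q(x,p)=\frac{P(z(p),w(x))-P(z(p),w(p))}{w(x)-w(p)}.$$
Then $q$ is a polynomial, $q(p,p)\neq 0$, and $q(x,p)=0$ if $\zeta=0$ and $x\neq p$. Define
$$b_i=q\frac{\overline\zeta_i}{|\zeta|^2},\qquad \beta=q\,\frac{\overline\zeta_2d\overline z_1-\overline\zeta_1d\overline z_2}{|\zeta|^4}.$$
For fixed $p\in B$, we have in the sense of distributions on $M_0$
\begin{equation}\label{koszul}
\zeta_1b_1+\zeta_2b_2=q,\qquad\dbar b_1=\zeta_2\beta,\qquad\dbar b_2=-\zeta_1\beta,\qquad\dbar\beta=0.
\end{equation}
For the last identity, note that $\dbar$ of the Bochner-Martinelli form is a sum of Dirac masses at the points where $\zeta=0$. Since $p\notin M_0$, they are all killed by $q$.

Regard $b_i,\beta$ as kernels of integral operators acting on $h\in L^5(B,d\lambda)$. As $|\zeta|^{-3}\in L^{5/4}_{loc}(\C^2)$ and $w$ grows polynomially in $z$, there is $a_0$ with
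$$|b_ih|+|\beta h|\leq C(1+|z|)^{a_0}\|h\|_{L^5}.$$
Apply the $L^2$ estimate on $M_0$ to $\beta h\wedge dz_1\wedge dz_2$, with the weight $(1+|z|^2)^{-a}$, whose curvature is $a\gamma$. For large $a$, the minimal solution defines a bounded linear operator $U:L^5(B)\to L^2_a$ with $\dbar Uh=\beta h$. Write $(\zeta_iU)h=z_iUh-U(z_ih)$; these two operations commute. By (\ref{koszul}),
$$\Phi_1=b_1-\zeta_2U,\qquad\Phi_2=b_2+\zeta_1U$$
are bounded operators from $L^5(B)$ to $\mathcal{H}_{a+1}$, and $\zeta_1\Phi_1+\zeta_2\Phi_2=q$.

By Claim \ref{clrational}, $\Phi_i$ has a kernel of the form $\sum_je_j(x)c_{ij}(p)$. The sum is finite, the $e_j$ are rational, and $c_{ij}\in L^{5/4}(B)$. Testing on a countable dense set of points $x\in M_0$, we find that for almost every $p\in B$,
$$\sum_{i,j}(z_i(x)-z_i(p))e_j(x)c_{ij}(p)=q(x,p)$$
as rational functions of $x\in X_0$. Choose such a $p$ away from the poles of the $e_j$, and put $x=p$. We get $q(p,p)=0$, a contradiction.
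\end{proof}

Next we construct the cut-off functions.

\begin{lemma}\label{cutoff}
There are smooth compactly supported functions $g_j\geq 0$ on $M$, and a smooth compactly supported signed measure $\mu$, such that
$$dd^cg_j\wedge\omega=\nu_j-\mu,$$
where $\nu_j$ is a probability measure with $\nu_j\leq\epsilon_jdV$ and $\epsilon_j\to 0$. Moreover, there are a smooth function $G$ and constants $c_j$ such that on each compact set, $g_j=G+c_j$ for large $j$.
\end{lemma}
\begin{proof}
If $M$ is nonparabolic, let $G>0$ be the minimal Green function, smoothed near its pole. By the Li-Yau estimate \cite{LY}, it tends to $0$ at infinity. If $M$ is parabolic, there is a harmonic function outside a compact set which tends to $+\infty$ at infinity (an Evans potential, see \cite{HN}). In that case let $-G$ be a smooth function on $M$ which agrees with it near infinity. In both cases $\mu=-dd^cG\wedge\omega$ has compact support. Its total mass is a positive multiple of $\int_{G=t}|\nabla G|$, for any regular level $t$ far out. We normalize this mass to be $1$.

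Take $t_j\to 0^+$ in the first case and $t_j\to-\infty$ in the second. Let $I_j$ be the interval with endpoints $t_j,2t_j$. Choose a smooth convex function $\chi_j$ which vanishes to the left of $I_j$, has slope $1$ to the right of $I_j$, and satisfies $\chi_j''\leq 2/|t_j|$. Put $g_j=\chi_j(G)$. For large $j$, the required identity holds with $\nu_j=\chi_j''(G)\,dG\wedge d^cG\wedge\omega$, and $\nu_j$ has mass $1$ by Stokes' theorem.

It remains to bound the density. Fix $o\in M$. Let $G(y)\in I_j$ and $r=d(o,y)$; note that $r\to\infty$ uniformly as $j\to\infty$. By the Cheng-Yau Harnack inequality \cite{CY}, $|t_j|/C\leq|G|\leq C|t_j|$ on $B(y,r/4)$. The flux through the level sets is constant, so the coarea formula gives $\int_{B(y,r/4)}|\nabla G|^2\leq C|t_j|$. By the Bochner formula, $|\nabla G|^2$ is subharmonic on this ball. The mean value inequality \cite{LS} and volume comparison yield
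$$\chi_j''|\nabla G|^2(y)\leq\frac{C}{\vol B(y,r/4)}\leq\frac{C}{\vol B(o,r)}.$$
The right side tends to zero, because $M$ has infinite volume.
\end{proof}

A \emph{model} is a smooth projective surface $X$ with function field $\F$, on which $[1:z_1:z_2]$ is a morphism to $\PP^2$. Any two models are dominated by a third. Let $H$ be the pullback of the hyperplane class, and let $\omega_H$ be the pullback of the Fubini-Study form. Then $H$ is nef and big. Let $f=f_X:M\dashrightarrow X$ be the natural meromorphic map. For a suitable polynomial $Q\neq 0$, it is an open embedding on $W=M_0\cap\{Q(z)\neq 0\}$. The set $M\backslash W$ is analytic, and $f(W)$ has full measure in $X$ by Proposition \ref{propnull}.

For a smooth $(1,1)$-form $\alpha$ on $X$, define
$$T_j(\alpha)=\int_Mg_j\,\omega\wedge f^*\alpha,\qquad a_j=T_j(\omega_H),\qquad R_j=\int_Mg_j\,\omega\wedge\rho\geq 0.$$
The numbers $a_j,R_j$ do not depend on the model. For every locally integrable $u$ on $M$, we have
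\begin{equation}\label{green}
\int_Mg_j\,\omega\wedge dd^cu=\int u\,d\nu_j-\int u\,d\mu.
\end{equation}
Below, $O(1)$ is bounded in $j$, but may depend on $X$ and on the forms involved. Taking $u=\varphi\circ f$ with $\varphi$ smooth on $X$, we get $T_j(dd^c\varphi)=O(1)$. Indeterminacy points cause no trouble here, as one sees by computing on a resolution of $f$.

\begin{prop}\label{propnevanlinna}
Let $X$ be a model. Let $\alpha_E$ and $\kappa$ be smooth closed $(1,1)$-forms representing an effective divisor $E$ and $-K_X$ respectively. Then
\begin{equation}\label{ineqs}
T_j(\alpha_E)\geq -O(1),\qquad T_j(\kappa)\geq\frac{a_j}{m}-O(1).
\end{equation}
Furthermore, $a_j\to\infty$, and the currents $T_j/a_j$ have bounded mass.
\end{prop}
\begin{proof}
Let $\sigma$ be the section defining $E$, with a metric of curvature $\alpha_E$ such that $|\sigma|\leq 1$. The function $u=\log|\sigma\circ f|^2\leq 0$ satisfies $dd^cu\geq-f^*\alpha_E$. So (\ref{green}) gives the first inequality.

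If $\int_Me^udV<\infty$, Jensen's inequality and (\ref{green}) give
\begin{equation}\label{jensen}
\int_Mg_j\,\omega\wedge dd^cu\leq\log\Big(\epsilon_j\int_Me^udV\Big)-\int u\,d\mu=\log\epsilon_j+O(1).
\end{equation}
We use this twice. First take $u=\log\sum|s_i|^2$, which is allowed by (\ref{sl2}). By Poincar\'e-Lelong, $dd^cu\geq f^*\omega_H-m\rho$. Hence
\begin{equation}\label{first}
a_j\leq mR_j+O(1).
\end{equation}
Next let $\Theta$ be a smooth volume form on $X$ with $-dd^c\log\Theta=\kappa$, and take $u=\log(f^*\Theta/dV)$. Since $f$ is injective on $W$, we have $\int e^udV\leq\int_X\Theta$. The ramification divisor is effective, so $dd^cu\geq\rho-f^*\kappa$. Hence
\begin{equation}\label{second}
T_j(\kappa)\geq R_j+\log\frac{1}{\epsilon_j}-O(1).
\end{equation}
Now (\ref{first}) and (\ref{second}) give the second inequality in (\ref{ineqs}).

A multiple of $H$ is the sum of an ample divisor and an effective divisor. So the first inequality bounds the mass of $T_j$ by $Ca_j+O(1)$. By (\ref{second}) this mass tends to infinity, and therefore so does $a_j$.
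\end{proof}

Fix a nonprincipal ultrafilter on $\mathbb{N}$, and let $T_X$ be the weak limit of $T_j/a_j$ along it. This is a positive $dd^c$-closed $(1,1)$-current on $X$. If $X'$ dominates $X$, then $T_{X'}$ pushes forward to $T_X$. By the $\partial\dbar$-lemma, pairing with closed forms defines a class $N_X\in H^{1,1}(X,\mathbb{R})$. With $\delta=1/m$, Proposition \ref{propnevanlinna} gives, on \emph{every} model,
\begin{equation}\label{class}
N_X\cdot H=1,\qquad -K_X\cdot N_X\geq\delta,\qquad N_X\cdot E\geq 0\ \text{ for all curves }E.
\end{equation}
In particular $H^0(X,K_X)=0$. Thus $N_X$ is the class of a nef $\mathbb{R}$-divisor.

We say that $x\in M$ is \emph{good} for $X$ if $f_X$ is holomorphic and locally biholomorphic at $x$.

\begin{prop}\label{propclosed}
$T_X$ is closed. If $x$ is good for $X$, then $T_X=0$ near $f(x)$.
\end{prop}
\begin{proof}
Let $U$ be a small neighborhood of a good point, identified with $f(U)$. Since $f$ is injective on $W$, the part of $W\backslash U$ which maps to $f(U)$ has measure zero. So on $U$ we have $T_j=(G+c_j)\omega$ for large $j$. Therefore
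\begin{equation}\label{comega}
T_X=c\,\omega\ \text{ on }U,\qquad c=\lim c_j/a_j\in[0,\infty).
\end{equation}
In particular, $T_X$ is closed on $f(W)$.

We use the finite energy theorem of Forn{\ae}ss-Sibony \cite{FS}; see also \cite[(2.1)]{DNS}. It says that a positive $dd^c$-closed $(1,1)$-current on a compact K\"ahler surface can be written as $\Omega+\partial S+\overline{\partial S}+dd^cu$, where $\Omega$ is smooth and closed, $S$ is a $(0,1)$-current, and the $(2,0)$-form $\beta=\partial\overline S$ is in $L^2$. For $T_X$ this gives $\partial T_X=-\dbar\beta$. So $\beta$ is holomorphic on $f(W)$. Being square integrable, it extends from $W$ to $M_0$, as $v\,dz_1\wedge dz_2$ with $v\in\mathcal{H}_0$. By Claim \ref{clrational} and Proposition \ref{propnull}, $\beta$ agrees almost everywhere on $X$ with a rational $2$-form. A square integrable rational $2$-form is holomorphic, and $H^0(X,K_X)=0$. Thus $\beta=0$ and $T_X$ is closed.

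The absolutely continuous part of a closed positive $(1,1)$-current $T$ on a compact K\"ahler surface satisfies $\int T_{ac}^2<\infty$, by \cite[Section 2]{Bo}. So (\ref{comega}) gives $\int_W(c\omega)^2<\infty$. As $M$ has infinite volume, $c=0$.
\end{proof}

\begin{claim}\label{clgood}
If $f_X$ is holomorphic at $x$, then $x$ is good for some model dominating $X$.
\end{claim}
\begin{proof}
This is the usual factorization argument for birational maps of surfaces. Assume that the Jacobian of $f$ vanishes at $x$. Let $X_1$ be the blow-up of $X$ at $f(x)$, and let $f_1$ be the lift of $f$.

Suppose $f_1$ is not holomorphic at $x$. Resolve it by point blow-ups $\tilde U\to U$ over $x$. Some exceptional curve $E'\subset\tilde U$ maps onto the exceptional curve of $X_1$. At a general point of $E'$, the map $\tilde U\to X_1$ has the form $(y_1,y_2)\mapsto(y_1^e,y_2)$, and $e=1$ by injectivity on $W$. So the Jacobian of $\tilde U\to X$ vanishes to order one along $E'$. But it is the product of the Jacobians of $\tilde U\to U$ and of $f$, and both vanish along $E'$. This is a contradiction.

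Hence $f_1$ is holomorphic at $x$. By the chain rule, its Jacobian has smaller order at $x$ than that of $f$. We conclude by induction.
\end{proof}

If $X'$ dominates $X$, then $N_{X'}$ is the pullback of $N_X$ minus an effective exceptional divisor, because $N_{X'}$ is nef. In particular $0\leq N_{X'}^2\leq N_X^2$. Let $v_0=\inf N_X^2$, taken over all models. Again there are two cases.

\medskip

First assume $v_0>0$. Put $b=v_0/2$. On each model, (\ref{class}) gives
$$(N_X-bH)^2>0,\qquad (N_X-bH)\cdot N_X>0.$$
So $N_X-bH$ is big, and $N_X$ contains a closed current $S_X\geq b\,\omega_H$.

Fix a model $X$, and let $M'$ be the complement of the discrete indeterminacy set of $f_X$. Exhaust $M'$ by relatively compact open sets $\Omega_k$. By Claim \ref{clgood} and compactness, there are finitely many models over $X$ such that each point of $\Omega_k$ is good for one of them. Let $X_k$ dominate all of these. As $T_{X_k}$ is closed, we may write
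$$S_{X_k}-T_{X_k}=dd^cu_k.$$
Push this identity down to each of the finitely many models, and apply Proposition \ref{propclosed}. We find that $u_k$, viewed as a function on $M$, agrees almost everywhere on $\Omega_k$ with a psh function. Moreover, $dd^cu_k\geq b\gamma$ on $\Omega_k\cap W$.

On $X$ we have $u_k=\varphi_k-\varphi$, where $\varphi$ is a fixed potential of $T_X$ and the $\varphi_k$ are $\theta$-psh for a fixed smooth form $\theta\in N_X$. Normalize by $\sup\varphi_k=0$. Then a subsequence of $u_k$ converges in $L^1(X)$, hence in $L^1_{loc}(W)$. Consequently it is locally uniformly bounded above on $W$. The same holds on $M'$, by the maximum principle on small discs whose boundaries avoid the analytic set $M'\backslash W$. Thus the limit is a psh function $u$ on $M'$. It extends across the discrete set $M\backslash M'$, and $dd^cu\geq b\gamma$ on $W$.

Pick $x\in W$ at which the Lelong number of $u$ is zero, and a cut-off function $\chi$ in a small chart around $x$. For large $l$, the function
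$$\psi=lu+3\chi\log|z-z(x)|^2$$
is psh on $M$ and strictly psh near $x$. By Skoda's integrability theorem, $e^{-lu}$ is integrable on a neighborhood of $x$. Let $\chi'$ be a cut-off function around $x$, supported in a sufficiently small part of this neighborhood. Lemma \ref{l2}, with $k=0$ and $\sigma=\chi'z_1$, gives a holomorphic function on $M$ with differential $dz_1$ at $x$.

\medskip

Now assume $v_0=0$.

\begin{prop}\label{propruling}
There are a model $X_1$ and a morphism $\Pi:X_1\to\Sigma$ onto a smooth projective curve, whose general fiber $F$ is $\PP^1$ and satisfies $N_{X_1}\cdot F=0$.
\end{prop}
\begin{proof}
Choose $X$ with $N_X^2<\delta^2/6$, and put $\tau=6/\delta$. Then $(K_X+\tau N_X)\cdot N_X<0$, so $K_X+\tau N_X$ is not pseudoeffective. Since $N_X$ is nef, the cone theorem gives an extremal ray on which both $K_X+\tau N_X$ and $K_X$ are negative. Such a ray is spanned by a $(-1)$-curve, by a fiber of a $\PP^1$-bundle, or by a line in $\PP^2$; see \cite[Theorems 1.24 and 1.28]{KM}. In the first case we contract the curve. The pushforward $N'$ of $N_X$ is still nef, and the sum of the new canonical class and $\tau N'$ is still not pseudoeffective. After finitely many steps, we reach a fiber or a line whose $N'$-degree is less than $3/\tau=\delta/2$.

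Take the ruling, or a pencil of lines, and resolve it on a model $X_1$ over $X$. As $N_{X_1}$ is the pullback of $N'$ minus an effective divisor, we obtain $\Pi:X_1\to\Sigma$ with
$$0\leq\eta:=N_{X_1}\cdot F<\delta/2.$$

Let $X'$ be any model over $X_1$. Then $N_{X'}\cdot F=\eta$. Contract $X'$ over $\Sigma$ to a $\PP^1$-bundle $Y$. Let $E_i$ be the total transforms of the exceptional curves, and write
$$N_{X'}=N_Y-\sum m_iE_i,\qquad K_{X'}=K_Y+\sum E_i.$$
Both $E_i$ and $F-E_i$ are numerically equivalent to effective divisors, so $0\leq m_i\leq\eta$. Let $g$ be the genus of $\Sigma$. The class $N_Y+\frac{\eta}{2}K_Y$ has degree zero on $F$. So it is a multiple of $F$, and its square is zero. As $K_Y^2=8(1-g)$, this says
$$N_Y^2=\eta\,(-K_Y\cdot N_Y)-2(1-g)\eta^2.$$
Together with (\ref{class}), we get
\[\begin{aligned}
N_{X'}^2=N_Y^2-\sum m_i^2&\geq\eta\Big(-K_Y\cdot N_Y-\sum m_i\Big)-2\eta^2\\
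&=\eta\,(-K_{X'}\cdot N_{X'})-2\eta^2\\
&\geq\eta(\delta-2\eta).
\end{aligned}\]
The infimum of the left side over $X'$ is $v_0=0$, while $\delta-2\eta>0$. Hence $\eta=0$.
\end{proof}

Let $X'$ be a model over $X_1$. By the Hodge index theorem, $N_{X'}=aF$ with $a=1/(H\cdot F)>0$. Write $T_{X'}=a\,\Pi^*\omega_\Sigma+dd^c\varphi$, where $\omega_\Sigma$ is a smooth area form of mass $1$. On each smooth fiber, $\varphi$ is subharmonic or identically $-\infty$, hence constant. So $\varphi$ descends to an $a\omega_\Sigma$-subharmonic function away from the critical values. It is bounded above, so it extends across them. Therefore
$$T_{X'}=\Pi^*\vartheta$$
for a positive measure $\vartheta$ on $\Sigma$ of mass $a$. Since the currents are compatible under pushforward, $\vartheta$ does not depend on $X'$.

Pick $t$ in the support of $\vartheta$. As $\Pi$ is an open map, the whole fiber over $t$ lies in the support of $T_{X'}$, on every model $X'$ over $X_1$. By Claim \ref{clgood} and Proposition \ref{propclosed}, the map $\Pi\circ f_{X_1}$ omits the value $t$ wherever $f_{X_1}$ is holomorphic. Compose it with a nonconstant regular function on the affine curve $\Sigma\backslash\{t\}$. We obtain a nonconstant holomorphic function outside a discrete subset of $M$, and it extends by Hartogs' theorem. The proof of Theorem \ref{main} is now finished.

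\medskip
\medskip

Proof of Corollary \ref{corcurve}:

Let $E$ be the curve. If $M$ is noncompact, Theorem \ref{main} gives a nonconstant holomorphic function $u$. After subtracting a constant, $u$ vanishes along $E$ to a finite order $e\geq 1$. It then defines a nonzero section of $\mathcal{O}(-eE)|_E$. This is impossible, since the degree of that bundle is negative.

\medskip
\medskip

Proof of Corollary \ref{corball}:

Let $u$ be holomorphic on $X\backslash B$. Take a slightly smaller ball which still contains $B$. By Hartogs' theorem, the restriction of $u$ to the outside of this ball extends to $X$. So $u$ is constant there, and hence on the connected set $X\backslash B$. Now Theorem \ref{main} applies.

\begin{thebibliography}{99}

\bibitem{Bo} S. Boucksom, \emph{On the volume of a line bundle}, Internat. J. Math. 13 (2002), 1043--1063.

\bibitem{BFJ} S. Boucksom, C. Favre and M. Jonsson, \emph{Degree growth of meromorphic surface maps}, Duke Math. J. 141 (2008), 519--538.

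\bibitem{CG} J. Carlson and P. Griffiths, \emph{A defect relation for equidimensional holomorphic mappings between algebraic varieties}, Ann. of Math. 95 (1972), 557--584.

\bibitem{CY} S.-Y. Cheng and S.-T. Yau, \emph{Differential equations on Riemannian manifolds and their geometric applications}, Comm. Pure Appl. Math. 28 (1975), 333--354.

\bibitem{DL} J. Dai and G. Liu, \emph{Holomorphic functions, limits and deformation finiteness for noncollapsed K\"ahler manifolds}, arXiv:2612.26793.

\bibitem{DPS} V. Datar, V. P. Pingali and H. Seshadri, \emph{Uniformisation of complete K\"ahler surfaces with positive sectional curvature}, arXiv:2604.11220.

\bibitem{De} J.-P. Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\dbar$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982), 457--511.

\bibitem{DP} K. Diederich and P. Pflug, \emph{\"Uber Gebiete mit vollst\"andiger K\"ahlermetrik}, Math. Ann. 257 (1981), 191--198.

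\bibitem{DNS} T.-C. Dinh, V.-A. Nguy\^en and N. Sibony, \emph{Unique ergodicity for foliations on compact K\"ahler surfaces}, Duke Math. J. 171 (2022); arXiv:1811.07450.

\bibitem{Do} X. Dong, \emph{On Picard's problem via Nevanlinna theory}, arXiv:2405.09659.

\bibitem{EKL} L. Ein, O. K\"uchle and R. Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. 42 (1995), 193--219.

\bibitem{FS} J. E. Forn{\ae}ss and N. Sibony, \emph{Harmonic currents of finite energy and laminations}, Geom. Funct. Anal. 15 (2005), 962--1003.

\bibitem{GW} R. E. Greene and H. Wu, \emph{$C^\infty$ convex functions and manifolds of positive curvature}, Acta Math. 137 (1976), 209--245.

\bibitem{HN} W. Hansen and I. Netuka, \emph{On the existence of Evans potentials}, Math. Ann. 356 (2013), 1283--1302.

\bibitem{HK} J.-M. Hwang and J. Keum, \emph{Seshadri-exceptional foliations}, Math. Ann. 325 (2003), 287--297.

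\bibitem{KM} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem{LS} P. Li and R. Schoen, \emph{$L^p$ and mean value properties of subharmonic functions on Riemannian manifolds}, Acta Math. 153 (1984), 279--301.

\bibitem{LY} P. Li and S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. 156 (1986), 153--201.

\bibitem{L1} G. Liu, \emph{On Yau's uniformization conjecture}, Camb. J. Math. 7 (2019), 33--70.

\bibitem{L2} G. Liu, \emph{Complete K\"ahler manifolds with nonnegative Ricci curvature}, arXiv preprint, April 2024.

\bibitem{LZ} G. Liu and B. Zhu, \emph{Noncompactifiable K\"ahler threefolds with positive Ricci curvature}, arXiv:2611.25716.

\bibitem{Mc} M. McQuillan, \emph{Diophantine approximations and foliations}, Publ. Math. IH\'ES 87 (1998), 121--174.

\bibitem{Mok} N. Mok, \emph{An embedding theorem of complete K\"ahler manifolds of positive Ricci curvature onto quasi-projective varieties}, Math. Ann. 286 (1990), 373--408.

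\bibitem{NT} L. Ni and L.-F. Tam, \emph{Plurisubharmonic functions and the structure of complete K\"ahler manifolds with nonnegative curvature}, J. Differential Geom. 64 (2003), 457--524.

\bibitem{OAI} OpenAI, \emph{Uniformization of complete K\"ahler manifolds with positive bisectional curvature}, preprint, September 2026, github.com/openai/math.

\bibitem{St} K. Stein, \emph{Analytische Zerlegungen komplexer R\"aume}, Math. Ann. 132 (1956), 63--93.

\bibitem{W} H. Wang, \emph{A dimension estimate for polynomial growth holomorphic functions}, arXiv:2610.16174.

\bibitem{Y1} S.-T. Yau, \emph{Some function-theoretic properties of complete Riemannian manifold and their applications to geometry}, Indiana Univ. Math. J. 25 (1976), 659--670.

\bibitem{Y2} S.-T. Yau, \emph{Open problems in geometry}, in: Chern, a great geometer of the twentieth century, International Press, 1992, 275--319.

\end{thebibliography}

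\end{document}
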